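\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sz}[1]{\langle #1\rangle}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\lcm}{lcm}
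\DeclareMathOperator{\Bohr}{Bohr}

\begin{document}
\title[Progressions with square difference]{Three term progressions with square difference in sparse sets of integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Bergelson and Leibman, a set of integers with positive upper density contains a progression $x,x+y^2,x+2y^2$ with $y\neq0$. Prendiville showed that density $(\log\log N)^{-c}$ in $[1,N]$ suffices. We lower the required density below every power of $1/\log N$. In particular, every set of positive integers whose reciprocals have divergent sum contains such a progression. We show that the squares can be replaced by their rational frequencies, and that these can be controlled by passing to a highly divisible progression, even though most of the relevant primes do not divide its modulus.
\end{abstract}

\maketitle

\section{Introduction and results}

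\subsection{Background}
A set of integers with positive upper density contains a three term arithmetic progression (Roth~\cite{Ro}) and two elements that differ by a nonzero square (Furstenberg~\cite{Fu}, S\'ark\"ozy~\cite{Sa}). The Polynomial Szemer\'edi Theorem of Bergelson and Leibman~\cite{BL} contains a common strengthening: such a set contains a configuration
\begin{equation}\label{E:pattern}
x,\quad x+y^2,\quad x+2y^2\qquad (y\neq0).
\end{equation}
The proof gives no bounds, and Gowers~\cite{Go} posed the problem of finding them.

The usual benchmark is the conjecture of Erd\H os that divergence of $\sum_{n\in A}1/n$ already forces arithmetic progressions in $A$. For three terms this was proved by Bloom and Sisask~\cite{BS1}, and Kelley and Meka~\cite{KM} then obtained a quasipolynomial bound. A proof for all lengths appears in the recent preprint~\cite{O1}. For a single square difference the benchmark was passed by Pintz, Steiger and Szemer\'edi~\cite{PSSz}, and much stronger bounds are given in~\cite{GS} and~\cite{O2}. For \eqref{E:pattern} far less is known. The best bound of which we are aware is the following.

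\begin{theorem*}[Prendiville~\cite{Pr}]
If $A\subset[1,N]$ contains no configuration \eqref{E:pattern}, then $|A|\ll N(\log\log N)^{-c}$.
\end{theorem*}

Progressions with other polynomial differences are treated in \cite{PSS,KKL2,AS,KMTT}. To our knowledge, none of these works saves a power of $\log N$ for a three term arithmetic progression with a nonlinear polynomial difference.

\subsection{Combinatorial results}
We save every power of $\log N$.

\begin{theorem}\label{T:main}
There exists $c>0$ such that for all large $N$, every set of integers $A\subset[1,N]$ with
$$
|A|\geq N\exp\Bigl(-c\,\frac{(\log\log N)^2}{\log\log\log N}\Bigr)
$$
contains a configuration \eqref{E:pattern}.
\end{theorem}

Thus a set avoiding \eqref{E:pattern} has $O(N/\log^2N)$ elements up to $N$. Partial summation gives the analog of the conjecture of Erd\H os:

\begin{corollary}
If $A\subset\N$ and $\sum_{n\in A}1/n=\infty$, then $A$ contains a three term arithmetic progression whose difference is a nonzero square.
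\end{corollary}

Tao and Ziegler~\cite{TZ} found \eqref{E:pattern} in every set of primes of positive relative density. Theorem~\ref{T:main} recovers this from the density of the primes alone, and allows relative density $(\log N)^{-K}$ for any $K$. By Behrend's example~\cite{Be}, density $\exp(-C\sqrt{\log N})$ does not suffice in Theorem~\ref{T:main}. We do not reach a bound of that shape, and we do not treat longer progressions.

\subsection{Rational frequencies}
Our plan parallels the work of Frantzikinakis and Kra~\cite{FK} on independent polynomials. They first show that only rational eigenvalues contribute to the averages. They then restrict the variable to multiples of an integer $q$, chosen so divisible that the projection on the $q$-periodic functions has essentially stopped growing.

The polynomials $y^2$ and $2y^2$ are dependent, and the first step is false for the functions being averaged. It does hold for the weight carried by the common difference. In Section~\ref{S:prelim} we define a normalized measure $\nu$ on the squares in a residue class, depending on a parameter $w$, and the part $\nu_{\leq R}$ of its Fourier expansion coming from rationals with denominator up to about $R$. Put $W=\prod_{p\leq w}p$. In Section~\ref{S:char} we show:

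\begin{theorem}\label{T:char}
There exists $C$ with the following property. Let $w\geq C$, $0<\delta\leq1/W$, $R\geq\exp(\log^C(1/\delta))$, and let $X\geq R^{3w}$ be an integer. If $A_+\subset[1,X]$ and $A_-\subset[-X,-1]$, then
$$
\sum_{x\in\Z}\Bigl|\frac1X\sum_{n=1}^X(\nu-\nu_{\leq R})(n)\,\one_{A_+}(x+n)\,\one_{A_-}(x-n)\Bigr|^2\leq\delta X .
$$
\end{theorem}

The strategy of the proof is that of the comparison theorems in \cite{PSS,KKL2,AS}. There $w$ is taken large in terms of the accuracy $\delta$, so that the rational frequencies disappear. Here $\delta$ may be arbitrarily small in terms of $w$.

This matters for the second step. An integer $q\leq N$ can absorb the primes only up to about $\log N$. Each remaining prime $p$ biases the squares by about $p^{-1/2}$, which can be far more than the density of $A$. The main new ingredient is a moment estimate (Proposition~\ref{P:moment}) that bounds the total effect of these primes \emph{relative} to the expected number of progressions. It combines the sifting identity of Kelley and Meka~\cite{KM} with a variant of the level $d$ inequality of Green and Sawhney~\cite{GS}. In Section~\ref{S:rec} we find a piece of $A$ to which the estimate applies and prove Theorem~\ref{T:main}.

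\section{Correlations with rational frequencies}

\subsection{Preliminaries}\label{S:prelim}
The letters $C,c$ denote positive absolute constants that may change from line to line. We write $e(t)=e^{2\pi it}$, and $\den\xi$ for the denominator of $\xi\in\Q/\Z$. The number of prime factors of $u$ is $\Omega(u)$ with multiplicity and $\omega(u)$ without. Averages and norms on finite sets use the uniform probability measure, and for periodic functions they are taken over a period.

Throughout, $w$ is an integer larger than a suitable absolute constant. A positive integer is \emph{rough} if it is coprime to $W$. \emph{The letters $u,v$ always denote rough integers.} Let $\sz u$ be obtained from $u$ by replacing each prime factor with the next power of two. This function is completely multiplicative, and
$$
u\leq\sz u\leq2^{\Omega(u)}u\leq u^2,\qquad \Omega(u)\leq\log u/\log w .
$$

Let $J$ be the set of $j\in[1,2W]$ with $j^2\equiv1\pmod{4W}$. For $n\in\N$, put $\nu(n)=y/|J|$ if $4Wn+1=y^2$ with $y\in\N$, and $\nu(n)=0$ otherwise. Writing $y=j+2Wz$, we have
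$$
n=P_j(z):=Wz^2+jz+(j^2-1)/(4W),\qquad y=P_j'(z).
$$
For $\xi\in\Q/\Z$, let $G(\xi)=\E_z\,e(-\xi P_j(z))$. If $p\mid W$, then $P_j$ permutes the residues modulo every power of $p$. So $G(\xi)=0$ unless $\den\xi$ is rough. If $\den\xi=u$, then $G(\xi)$ is a Gauss sum that does not depend on $j$, and $|G(\xi)|=u^{-1/2}$. Define
$$
\nu_u(n)=\sum_{\den\xi=u}G(\xi)e(\xi n),\qquad \nu_{\leq R}=\sum_{\sz u\leq R}\nu_u .
$$
Then $\sum_{v\mid u}\nu_v(n)$ is the number of square roots of $4Wn+1$ modulo $u$. Hence $\nu_u$ is real, $\nu_{uv}=\nu_u\nu_v$ for coprime $u,v$, and
\begin{equation}\label{E:local}
\|\nu_u\|_2\leq1,\qquad \|\nu_u\|_\infty\leq u^{1/2},\qquad
\nu_p(n)=\Bigl(\frac{4Wn+1}{p}\Bigr),\qquad
\|\nu_{p^k}\|_1\leq2p^{-\lfloor k/2\rfloor}.
\end{equation}
For the last bound, note that when $y$ has $p$-adic valuation $i$, the distribution of $y^2$ is invariant under translation by $p^{2i+1}$. So the valuations $i<\lfloor k/2\rfloor$ contribute nothing to $\nu_{p^k}$.

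\begin{definition}
A finite set $B\subset\Z$ is \emph{$Z$-equidistributed} if $|\E_{n\in B}\,e(\xi n)|\leq1/Z$ whenever $1<\den\xi\leq Z$.
\end{definition}

On such a set, the function $u\one_{x+u\Z}$ has mean at most $2$ for every $u\leq Z$.

\subsection{A level inequality}
We use global hypercontractivity, which was introduced in~\cite{KLLM}. Let $F$ be a function on a finite product of cyclic groups of pairwise coprime orders. For a set $T$ of coordinates, let $L_TF$ be the part of the Fourier expansion of $F$ whose frequencies are nonzero in every coordinate of $T$. Let $N_\theta$ multiply each frequency having $k$ nonzero coordinates by $\theta^k$.

\begin{theorem}[{\cite[Corollary 4.7]{KLiM}; see \cite[Section 2]{GS}}]\label{T:hyper}
Suppose that $\|L_TF(x_T,\cdot)\|_2\leq\gamma$ for every $T$ and every value $x_T$ of the coordinates in $T$. Then $\|N_{1/(5m)}F\|_m\leq\gamma$ for every $m\geq2$.
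\end{theorem}

For $g\colon B\to[0,\infty)$, put $\hat g(\xi)=\E_{n\in B}\,g(n)e(-\xi n)$ and $g^{u,x}=u\one_{x+u\Z}\,g$, and let
$$
\cE_V(g)^2=\sum_{u\leq V}\sum_{\den\xi=u}|\hat g(\xi)|^2,\qquad
S_V(g)=1+\max_{u\leq V,\ x\in\Z}\E_B\, g^{u,x}.
$$
The next lemma is proved by the method of~\cite{GS}. We need a form that involves only moduli up to $V$.

\begin{lemma}\label{L:level}
Let $m\geq2$ be even, let $B$ be $V^m$-equidistributed, and let $0\leq g\leq2^m$. Then
$$
\cE_V(g)\leq4V^{1/m}(20m)^{\log V/\log w}S_V(g).
$$
\end{lemma}

\begin{proof}
Put $d=\lfloor\log V/\log w\rfloor$ and $g_v(x)=\sum_{\den\xi=v}\hat g(\xi)e(\xi x)$. The usual formula for Ramanujan sums gives, for coprime $t$ and $v$,
\begin{equation}\label{E:ram}
g_{tv}(x)=\sum_{s\mid t}\mu(t/s)\,(g^{s,x})_v(x).
\end{equation}
Choose $u\leq V$ and $x_0$ so that, with $g'=g^{u,x_0}$, the quantity
$$
\cE^2=\sum_{v\leq V/u,\ (v,u)=1}\|g'_v\|_2^2
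$$
is as large as possible. Then $\cE_V(g)\leq\cE$. With $v$ in the same range, put $F=\sum_vg'_v$ and $F^*=\sum_v(5m)^{\omega(v)}g'_v$. We regard these as functions with one coordinate for each prime.

We have $L_TF^*=\sum_{t,v}(5m)^{\omega(tv)}g'_{tv}$, where $t$ has set of prime factors $T$, the integers $t,u,v$ are pairwise coprime, and $tuv\leq V$. Fix $x_T$ and expand by \eqref{E:ram}. There are at most $2^d$ values of $t$, and for each at most $2^d$ values of $s$ with $\mu(t/s)\neq0$. Each function $(g')^{s,x}$ equals $g^{us,x'}$ for some fixed $x'$. By orthogonality in $v$ and the maximality of $\cE$, we get $\|L_TF^*(x_T,\cdot)\|_2\leq(20m)^d\cE$. Theorem~\ref{T:hyper} gives $\|F\|_m\leq(20m)^d\cE$.

The function $F$ is real, and its Fourier coefficients have absolute sum at most $V\|F\|_2$. The frequencies of $F^m$ have denominators at most $V^m$. Hence $\E_BF^m\leq2\|F\|_m^m$. Since $g'\leq2^mV$, H\"older's inequality gives
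$$
\cE^2=\E_B\,g'F\leq(\E_B\,g')^{1-1/m}(2^mV\,\E_BF^m)^{1/m}\leq4V^{1/m}S_V(g)(20m)^d\cE .\qedhere
$$
\end{proof}

\subsection{The moment estimate}
Given finite sets $B,H\subset\Z$ and functions $f_\pm\colon B\times H\to[0,\infty)$, define
\begin{equation}\label{E:Fu}
F_u(a,b)=\E_{h\in H}\,\nu_u(h+a-b)\,f_+(a,h)\,f_-(b,h)\qquad(a,b\in B).
\end{equation}
In the applications $f_\pm(a,h)$ is a multiple of $\one_{A_\pm}(2a\pm h)$. Then $F_u(a,b)$ counts progressions with midpoint $a+b$, the difference being weighted by $\nu_u$.

\begin{proposition}\label{P:moment}
Let $r\geq2$, let $m\geq\max(1000r,\log w)$ be even, let $U\geq w$, and put $d=\lceil\log U/\log w\rceil$. Suppose that $B$ and $H$ are $U^{rm}$-equidistributed and that $f_\pm\leq2^{m/r}$. Suppose also that for every $\phi=u\one_{x+u\Z}$ with $u\leq U^r$,
\begin{equation}\label{E:hyp}
\Bigl\|\E_{a}\,\phi(a)\prod_{i=1}^rf_\pm(a,h_i)\Bigr\|_{L^m(H^r)}\leq4,\qquad
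\bigl\|\E_{h}\,\phi(h)f_+(a,h)f_-(b,h)\bigr\|_{L^m(B^2)}\leq4 .
\end{equation}
Let $\cU=\{u\colon U_0<\sz u\leq U\}$, where $U_0$ is arbitrary. Then for every $V\geq1$,
$$
\Bigl|\sum_{\bu\in\cU^r,\ \sz{\lcm\bu}=V}\E_{a,b}\prod_{i=1}^rF_{u_i}(a,b)\Bigr|\leq m^{Cdr}V^{-1/100}.
$$
\end{proposition}

\begin{proof}
We can assume that $V\leq U^r$. Write $Y\lesssim Y'$ if $Y\leq m^{O(dr)}Y'$. Each $u_i$ has at most $d$ prime factors, so $Q=\lcm\bu$ satisfies $Q\leq V\lesssim Q$. The number of $r$-tuples of rough integers up to $U$ whose least common multiple has a prescribed set of prime factors is at most
\begin{equation}\label{E:count}
\binom{dr+d}{d}^r\lesssim1 .
\end{equation}
Put $g^\pm_\bh(a)=\prod_if_\pm(a,h_i)$ and $g_{a,b}(h)=f_+(a,h)f_-(b,h)$. Apply Lemma~\ref{L:level}, and bound the maximum over at most $V^2$ residue classes by the $\ell^m$ norm. By \eqref{E:hyp},
\begin{equation}\label{E:energies}
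\|\cE_V(g^\pm_\bh)\|_{L^m(H^r)}\lesssim V^{3/m},\qquad
\E_{a,b}\,\cE_{\min(U,V)}(g_{a,b})^r\lesssim V^{3r/m}.
\end{equation}

For $\xi$ with $Q\xi=0$, let $c_\bu(\bh,\xi)=\E_t\,e(-\xi t)\prod_i\nu_{u_i}(h_i+t)$. Fourier expansion in $a-b$ gives $\E_{a,b}\prod_iF_{u_i}=\sum_\xi I(\bu,\xi)$, where
\begin{align}
I(\bu,\xi)&=\E_\bh\;c_\bu(\bh,\xi)\,\widehat{g^+_\bh}(-\xi)\,\widehat{g^-_\bh}(\xi)\label{E:I1}\\
&=\E_{a,b}\,\E_t\;e(\xi(a-b-t))\prod_i\E_h\,g_{a,b}(h)\nu_{u_i}(h+t).\label{E:I2}
\end{align}
Factor $u_i=u_i'u_i''$ and $Q=Q'Q''$, where the first factors contain exactly the primes that divide $\den\xi$. We use \eqref{E:I2} when $Q'$ is small and \eqref{E:I1} when it is large.

\smallskip
\emph{Terms with $\sz{Q'}\leq V^{1/5}$.} Fix $a,b$ and put
$$
K_u(t)=\E_h\,g_{a,b}(h)\nu_u(h+t),\qquad \gamma(u)^2=\sum_{\den\zeta=u}|\widehat{g_{a,b}}(\zeta)|^2 .
$$
Then $K_u$ has period $u$ and $\|K_u\|_2^2=\gamma(u)^2/u$. Let $Q_i=\lcm(u_1,\dots,u_i)$, with $Q_0=1$. The mean of $|K_{u_i}|^2$ on any class modulo $Q_{i-1}$ is at most
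$$
\gcd(u_i,Q_{i-1})\,\|K_{u_i}\|_2^2=\gamma(u_i)^2\,Q_{i-1}/Q_i .
$$
Integrating out the factors in the order $i=r,\dots,1$, we obtain
\begin{equation}\label{E:chain}
\E_t\prod_i|K_{u_i}(t)|\leq Q^{-1/2}\prod_i\gamma(u_i).
\end{equation}
Moreover, $I(\bu,\xi)=0$ unless every prime factor of $Q''$ divides at least two of the $u_i$, as one sees by averaging over the corresponding coordinate of $t$.

To sum over such $\bu''$, let $\zeta_p$ be independent random variables, equal to $2$ with probability $1/3$ and to $-1$ otherwise. They have mean zero, and all higher moments are at least $1$. For fixed $\bu'$, the sum of $\prod_i\gamma(u_i)$ over the relevant $\bu''$ is therefore at most $\E\prod_iY_i$, where
$$
Y_i=\sum_{v\leq\min(U,V)/u_i'}\gamma(u_i'v)\prod_{p\mid v}\zeta_p .
$$
At most $2^d$ values of $v$ share a set of prime factors, so $\|Y_i\|_2\leq2^d\cE_{\min(U,V)}(g_{a,b})$. Since $Y_i$ has degree at most $d$, the classical hypercontractive inequality \cite[Theorem 10.21]{OD} gives $\|Y_i\|_r\leq(Cr)^{d/2}\|Y_i\|_2$. By \eqref{E:count}, there are $\lesssim V^{2/5}$ pairs $(\bu',\xi)$. Using H\"older's inequality, \eqref{E:energies} and \eqref{E:chain}, the total contribution is
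$$
\lesssim V^{2/5-1/2+3r/m}\leq V^{-1/100}.
$$

\emph{Terms with $\sz{Q'}>V^{1/5}$.} We first separate the variables $\bu'$ and $\bu''$. Color the primes red or blue, independently and with equal probability. With probability $2^{-\omega(Q)}$, all primes of $Q'$ are red and all primes of $Q''$ are blue. So it suffices to fix a coloring and to bound the sum of $2^{\omega(Q)}I(\bu,\xi)$ over the terms with this property. We also fix the powers of two $\sz{u_i'}$, $\sz{u_i''}$ and $V'=\sz{Q'}$, for which there are $\lesssim1$ choices. Now $(\bu',\xi)$ and $\bu''$ range independently, and by the Chinese remainder theorem the sum equals
\begin{equation}\label{E:split}
\E_\bh\;\Psi(\bh)\sum_{\bu',\xi}2^{\omega(Q')}c_{\bu'}(\bh,\xi)\,\widehat{g^+_\bh}(-\xi)\,\widehat{g^-_\bh}(\xi),
\qquad \Psi(\bh)=\sum_{\bu''}2^{\omega(Q'')}c_{\bu''}(\bh,0).
\end{equation}

We have $c_{\bu''}(\bh,0)=\sum\prod_iG(\xi_i)e(\xi_ih_i)$, summed over $\den\xi_i=u_i''$ with $\sum_i\xi_i=0$. There are at most $\prod_iu_i''/Q''$ terms. So these periodic functions of $\bh$ are mutually orthogonal and have mean square at most $1/Q''$. Since $Q''\leq V/V'\lesssim Q''$, the mean of $|\Psi|^2$ over a period is $\lesssim1$.

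Next, $c_{\bu'}(\bh,\xi)$ is a product of local factors. If $p$ divides $Q'$ exactly once, the factor at $p$ is the mean of the Legendre symbol of a polynomial of degree at most $r$, twisted by a \emph{nontrivial} additive character. By Weil's bound it has modulus at most $rp^{-1/2}$. The other primes make up a powerful number. Consequently, for all $\bu'$ and $\xi$ in \eqref{E:split},
$$
|c_{\bu'}(\bh,\xi)|^2\lesssim\Phi(\bh):=\sum_\bs\frac{s}{V'}\Bigl(\E_t\prod_i|\nu_{s_i}(h_i+t)|\Bigr)^2 .
$$
Here $\bs$ ranges over the tuples of rough integers up to $U$, composed of red primes, for which $s=\lcm\bs$ is powerful and $s\leq V'$ (we allow $s=1$). The mean over a period of the last square is
$$
\E_{t,t'}\prod_i\E_h|\nu_{s_i}(h+t)\nu_{s_i}(h+t')| ,
$$
and this factors over the primes. At each prime, keep one index $i$ with the largest exponent, and bound the other factors by $1$ using \eqref{E:local}. The result is at most $\|\nu_s\|_1^2\leq4^{\omega(s)}s^{-2/3}$. There are $O(\sqrt{V'})$ powerful numbers up to $V'$, so $\Phi$ has mean $\lesssim(V')^{-1/6}$ over a period.

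As $\Phi$ and $\Psi$ involve primes of different colors, $\Phi|\Psi|^2$ also has mean $\lesssim(V')^{-1/6}$ over a period. It is a sum of $\lesssim V^3$ terms, each of size $\lesssim U^{2r}$ and of period at most $V^3$ in every variable. By equidistribution, replacing its mean by the mean over $H^r$ causes an error $\lesssim V^{3+3r}U^{2r-rm}\leq1/V$.

Finally, by \eqref{E:count}, each $\xi$ occurs in \eqref{E:split} with $\lesssim1$ tuples $\bu'$. By the Cauchy--Schwarz inequality and \eqref{E:energies}, the modulus of \eqref{E:split} is
$$
\lesssim\E_\bh\,|\Psi|\,\Phi^{1/2}\,\cE_V(g^+_\bh)\,\cE_V(g^-_\bh)\lesssim(V')^{-1/12}V^{6/m}\leq V^{-1/100}.\qedhere
$$
\end{proof}

For bounded functions, the hypothesis \eqref{E:hyp} is automatic. This gives:

\begin{corollary}\label{C:tail}
Fix an even $r\geq2$ and let $w$ be large in terms of $r$. If $0\leq f_\pm\leq1$ and $B,H$ are $R^w$-equidistributed, then for every $U_0\geq1$,
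$$
\Bigl\|\sum_{U_0<\sz u\leq R}F_u\Bigr\|_{L^r(B^2)}\ll_r U_0^{-1/(200r)}.
$$
\end{corollary}

\begin{proof}
Let $U\in[w,R]$ be a power of two. Apply Proposition~\ref{P:moment} with $m=2\lceil\log w\rceil$ and $\cU=\{u\colon\sz u=U\}$. Only powers of two $V\geq U$ occur, and $m^{Cdr}\leq U^{1/200}$. Hence $\|\sum_{\sz u=U}F_u\|_r^r\ll U^{-1/200}$. Now sum over $U$.
\end{proof}

\section{The rational frequencies are characteristic}\label{S:char}

In this section, $\|f\|_p=(X^{-1}\sum_x|f(x)|^p)^{1/p}$ for finitely supported functions on $\Z$. Inner products and Gowers norms are normalized in the same way.

\subsection{Control by Fourier coefficients}
For an integer $M\leq\sqrt X$, let
$$
\Lambda(f_0,f_1,f_2)=X^{-3/2}\sum_x\sum_{y=1}^Mf_0(x)f_1(x+y^2)f_2(x-y^2).
$$
Statements of the following kind go back to~\cite{PSS}. We need quasipolynomial bounds and an unbounded $f_0$, so we give a proof.

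\begin{proposition}\label{P:U2}
There exist an even integer $r_0$ and a constant $C$ with the following property. Let $0<\delta<1/10$, $K_0=\exp(\log^C(1/\delta))$ and $X\geq K_0$. Let $f_0,f_1,f_2$ be supported on $[-X,X]$, with $\|f_0\|_{r_0}\leq1$ and $|f_1|,|f_2|\leq1$. If $|\Lambda(f_0,f_1,f_2)|\geq\delta$, then $|\sum_xf_0(x)e(\theta x)|\geq X/K_0$ for some $\theta$.
\end{proposition}

We first state the results that we use, with the terminology of~\cite{LSS}. The letter $K$ denotes a quantity of the form $\exp(\log^{O(1)}(1/\delta))$ that may grow from one occurrence to the next. We may assume that $X$, and hence $M\gg\delta\sqrt X$, exceeds all of these. By a \emph{nilsequence} we mean a sequence $F(g(n)\Gamma)$ with $|F|\leq1$, where $G/\Gamma$ has degree $O(1)$, dimension $\log^{O(1)}(1/\delta)$ and complexity at most $K$, the sequence $g$ is polynomial, and $F$ has Lipschitz norm at most $K$. Its \emph{step} is that of $G$. A real polynomial is \emph{slow at scale $Y$} if, for each $j\geq1$, its coefficients of degree $j$ are within $KY^{-j}$ of integers. Horizontal characters and frequencies are viewed as real valued homomorphisms. Let $I=[-2X,2X]$.

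\begin{enumerate}
\item[(A)] (\cite[Theorem 1.1]{KKL1}.) There are $s\geq2$ and $C$ such that if $f_0,f_1,f_2$ are bounded by $1$ and supported on $I$, $0<\gamma<1/2$, $X\geq\gamma^{-C}$ and $|\Lambda(f_0,f_1,f_2)|\geq\gamma$, then $\|f_i\|_{U^s}\geq\gamma^C$ for each $i$.

\item[(B)] (\cite[Theorem 1.2]{LSS}.) If $f$ is bounded by $1$ and supported on $I$, and $\|f\|_{U^s}\geq1/K$, then $|\langle f,\psi\rangle|\geq1/K$ for some nilsequence $\psi$.

\item[(C)] (Leng's equidistribution theorem~\cite{Le}; see \cite[Theorem 5.4]{LSS}.) Let $G$ have step $\sigma$, and let $F$ have a frequency $\xi$ of height at most $K$ with respect to the last term $G_{(\sigma)}$ of the lower central series. Suppose that $g$ is polynomial on $\Z^3$ and $|\E_{n\in[1,M]^3}F(g(n)\Gamma)|\geq1/K$. Then there are at most $\dim G$ horizontal characters $\eta$, of height at most $K$, such that each $\eta\circ g$ is slow at scale $M$, and $\xi$ vanishes on all $\sigma$-fold commutators of elements of their common kernel.

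\item[(D)] (Factorization; see \cite[Appendix A]{Le}.) Let $\sigma\geq2$, let $F$ be as in (C), and let $g$ be polynomial on $\Z$. Suppose that there are horizontal characters as in the conclusion of (C), with each $\eta\circ g$ slow at scale $X$. Then, to any accuracy $1/K$ in $L^2[-4X,4X]$, the sequence $F(g(n)\Gamma)$ is a sum of at most $K$ nilsequences of step at most $\sigma-1$.
\end{enumerate}

We recall how (D) arises. The factorization lemma writes $g$ as the product of a smooth sequence, a sequence in the common kernel, and a rational sequence. Cut $[-4X,4X]$ into at most $K$ progressions on which the outer factors can be frozen. On each of these, the last term of the lower central series of the kernel acts trivially and can be divided out. The indicators of the progressions are then approximated by $1$-step nilsequences.

\begin{proof}[Proof of Proposition~\ref{P:U2}]
\emph{Step 1: unbounded functions.} If $r_0$ is large enough, (A) remains true, with a larger $C$, under the assumption $\|f_i\|_{r_0}\leq1$. Indeed, truncate each $f_i$ at height $1/\gamma$. The discarded part has $L^{2^s}$ norm at most $\gamma^{r_0/2^s-1}$, which is negligible both for $\Lambda$ and for the resulting lower bound on the $U^s$ norm.

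Also (B) remains true when $\|f\|_{2^s}\ll1$. To see this, write $\|f\|_{U^s}^{2^s}$ as a Gowers inner product. As a function of the entry at one vertex, this is the pairing with a dual function $g$ on $I$. By H\"older's inequality $g$ is bounded. We have $\|g\|_2\geq1/K$, and the Gowers--Cauchy--Schwarz inequality gives $\|g\|_2^2\ll\|g\|_{U^s}$. By (B), the entry can be replaced by $\one_I\psi$ for a nilsequence $\psi$, with the inner product remaining at least $1/K$ in modulus. Do this at all vertices but one, and then fix the shifts. We find that $f$ correlates with a nilsequence restricted to an interval. Smoothing the interval proves the claim.

\smallskip
\emph{Step 2: passing to nilsequences.} Let $g(z)=X^{-1/2}\sum_{y\leq M}f_0(z-y^2)f_2(z-2y^2)$. This function is supported on $I$ and satisfies $\|g\|_{r_0}\leq1$ and $\Lambda(f_0,\bar g,f_2)=\|g\|_2^2\gg\delta^2$. By Step 1, $g$ correlates with a nilsequence, which can therefore replace $f_1$. Treating $f_2$ in the same way, we obtain nilsequences with
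\begin{equation}\label{E:nil}
|\Lambda(f_0,\psi_1,\psi_2)|\geq1/K .
\end{equation}
Passing to a product, we write $\psi_i(n)=F_i(g(n)\Gamma)$ on one nilmanifold, of step $\sigma$. By Fourier expansion in $G_{(\sigma)}$, we can assume that $F_i$ has a frequency $\xi_i$ of height at most $K$. Apply the Cauchy--Schwarz inequality in $x$, substitute $x=x_0+t^2$, and fix $x_0\in I$ by averaging. This gives
\begin{equation}\label{E:three}
\E_{t\leq M}\bigl|\E_{y\leq M}\,\psi_1(x_0+t^2+y^2)\,\psi_2(x_0+t^2-y^2)\bigr|^2\geq1/K .
\end{equation}

\emph{Step 3: lowering the step.} Suppose that $\sigma\geq2$, and put $g_0(n)=g(x_0+n)$. Expand the square in \eqref{E:three} and apply (C) on $G^4$ to
$$
\bigl(g_0(t^2+y^2),\,g_0(t^2-y^2),\,g_0(t^2+z^2),\,g_0(t^2-z^2)\bigr).
$$
Let $\eta=(\eta_1,\dots,\eta_4)$ be one of the resulting characters, and write $\eta_i(g_0(n))=\sum_j\beta_{ij}n^j$. In the associated slow polynomial, the coefficients of $t^{2j}$ and $t^{2j-2}y^2$ are $\sum_i\beta_{ij}$ and $j(\beta_{1j}-\beta_{2j})$. So bounded nonzero multiples of $\eta_1+\dots+\eta_4$ and of $\eta_1-\eta_2$, composed with $g_0$, are slow at scale $X$.

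Let $\gamma_1,\dots,\gamma_\sigma\in G$ lie in the common kernel of all these characters. Then every $\eta$ vanishes on
$$
(\gamma_1^2,1,\gamma_1,\gamma_1),\qquad(\gamma_2,\gamma_2^{-1},1,1),\qquad(\gamma_i,\gamma_i,\gamma_i,\gamma_i)\quad(i\geq3).
$$
The commutator of these elements is $([\gamma_1,\dots,\gamma_\sigma]^2,1,1,1)$, and so $\xi_1([\gamma_1,\dots,\gamma_\sigma])=0$. Using $(1,\gamma_1^2,\gamma_1,\gamma_1)$ as the first element gives the same conclusion for $\xi_2$. Thus (D) applies to both sequences $\psi_i(x_0+n)$. Since $\Lambda$ is bounded on $L^2\times L^2\times L^\infty$, in any order, we can replace first $\psi_1$ and then $\psi_2$ in \eqref{E:nil} by nilsequences of smaller step.

\smallskip
\emph{Step 4: polynomial phases.} After $O(1)$ repetitions, \eqref{E:nil} and \eqref{E:three} hold with $\psi_i(x_0+n)=e(\sum_j\beta_{ij}n^j)$. Apply Weyl's inequality in three variables to \eqref{E:three}. For $j\geq2$, the coefficients of $t^{2j-2}y^2$ and $t^{2j-4}y^4$ are $j(\beta_{1j}-\beta_{2j})$ and $\binom j2(\beta_{1j}+\beta_{2j})$. So there is a positive integer $q\leq K$ such that $q\beta_{ij}$ is within $KX^{-j}$ of an integer for all $j\geq2$. Cutting $I$ into progressions, we approximate $\psi_i$ in $L^2(I)$ by a combination of linear phases whose coefficients have absolute sum at most $K$. Hence \eqref{E:nil} holds with two linear phases, and the result follows.
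\end{proof}

\subsection{Comparison with the rational part}
We need one classical estimate.

\begin{lemma}\label{L:weyl}
If $R\geq W$ and $X\geq R^{3w}$, then $\sum_{n\leq X}(\nu-\nu_{\leq R})(n)e(\theta n)\ll R^{-1/4}X$ for every $\theta$.
\end{lemma}

\begin{proof}
The sum for $\nu$ is an average of sums $\sum_zP_j'(z)e(\theta P_j(z))$. By Weyl's inequality it is $O(X^{1-c})$, unless $\theta=\beta-\xi$ with $\den\xi\leq X^{1/100}$ and $|\beta|\leq X^{-99/100}$. Summing geometric series gives the same statement for $\nu_{\leq R}$.

For such $\theta$, split $z$ into classes modulo $\den\xi$ and compare with an integral. The sum for $\nu$ equals $G(\xi)\int_0^Xe(\beta t)\,dt+O(X^{1-c})$. The sum for $\nu_{\leq R}$ satisfies the same formula if $\xi$ is one of its frequencies. Otherwise it is $O(X^{1-c})$, and in this case $|G(\xi)|\leq R^{-1/4}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:char}]
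Let $D(x)=X^{-1}\sum_n\nu(n)\one_{A_+}(x+n)\one_{A_-}(x-n)$, and define $D_U$ in the same way with $\nu_{\leq U}$. The supports force $1\leq n\leq X$ and $|x|\leq X$. The functions $D$ and $D_1$ are bounded. Apply Corollary~\ref{C:tail} with $B=[-X,X]$, $H=[-3X,3X]$ and $f_\pm(a,h)=\one_{A_\pm}(2a\pm h)$. Every $x\in[-X,X]$ has at least $X$ representations as $a+b$, and so
\begin{equation}\label{E:Dtail}
\|D_R-D_U\|_{r_0}\ll U^{-c}\qquad(1\leq U\leq R).
\end{equation}
In particular, $E=D-D_R$ satisfies $\|E\|_{r_0}\ll1$. Substituting $z=x-n$ and using Plancherel's theorem and Lemma~\ref{L:weyl}, we get
\begin{equation}\label{E:Eunif}
\sup_\theta\Bigl|\sum_xE(x)e(\theta x)\Bigr|\ll R^{-1/4}X .
\end{equation}

Take $U=R^{1/10}$ and expand $\nu_{\leq U}$ into its at most $U^2$ frequencies. The Fourier formula for three term progressions and \eqref{E:Eunif} give $\langle E,D_U\rangle\ll U^2R^{-1/4}$. By \eqref{E:Dtail}, it follows that $\langle E,D_R\rangle\ll R^{-c}$.

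Suppose that $\|E\|_2^2>\delta$. Then $\langle E,D\rangle\geq\delta/2$. Define
$$
f_0(4Wx)=E(x),\qquad f_1(4Wx+1)=\one_{A_+}(x),\qquad f_2(4Wx-1)=\one_{A_-}(x),
$$
and let these functions vanish elsewhere. By the definition of $\nu$,
$$
\sum_x\sum_{y\geq1}y\,f_0(x)f_1(x+y^2)f_2(x-y^2)\geq\delta X^2/2 .
$$
Replace $X$ by $5WX$ in the definition of $\Lambda$. Partial summation gives $|\Lambda(f_0,f_1,f_2)|\geq\delta^4$ for some $M$. Proposition~\ref{P:U2} now contradicts \eqref{E:Eunif}, provided that the constant in the lower bound for $R$ is large enough.
\end{proof}

\section{Spread sets and the recurrence result}\label{S:rec}

For the rest of the paper we put
$$
\alpha_0=\exp\Bigl(-c_0\frac{\log^2w}{\log\log w}\Bigr),\qquad\eps=w^{-2},\qquad\ell=w^3,
$$
where $c_0>0$ is a small absolute constant, chosen in the proof of Proposition~\ref{P:count}.

\subsection{Counting with spread functions}

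\begin{definition}
A function $f\colon B\times H\to[0,1/\alpha_0]$ is \emph{spread} if $\E_hf(a,h)$ is independent of $a$ and within $6\eps$ of $1$, and if all $[0,1]$-valued functions $\phi,\psi$ satisfy
\begin{equation}\label{E:spread}
\E_{a,h}\,f(a,h)\phi(a)\psi(h)\leq(1+2\eps)\,\E\phi\;\E\psi+e^{-\ell}.
\end{equation}
\end{definition}

\begin{proposition}\label{P:count}
Let $R\geq e^w$, let $B,H$ be $R^w$-equidistributed, and let $f_+,f_-$ be spread. Then $\sum_{\sz u\leq R}F_u(a,b)\geq1/2$ for all but a proportion $\alpha_0/4$ of the pairs $(a,b)\in B^2$.
\end{proposition}

\begin{proof}
Put $U=\alpha_0^{-1600}$, $r=2\lceil\log_2U\rceil$, $m=1000r^2$ and $d=\lceil\log U/\log w\rceil$. Then $w\leq U\leq R$ and $r\ll\log^2w$. The first two steps below follow Kelley, Lovett and Meka~\cite{KM,KLoM}.

\smallskip
\emph{Step 1: upper bounds.} Consider a simple bipartite graph with $k$ edges, in which the numbers of vertices and of edges are at most $3rw^2$. Attach variables in $B$ to one side and variables in $H$ to the other. Attach $f_+$ or $f_-$ to each edge, and a function $\phi_i$ with values in $[0,U^r]$ to each vertex. The mean of the product of all these functions is at most
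\begin{equation}\label{E:graph}
(1+2\eps)^k\Bigl(1+\prod_i\E\phi_i\Bigr).
\end{equation}
Indeed, remove the edges one at a time, applying \eqref{E:spread} with all other variables fixed. Each additive error is at most $e^{-\ell}(U^r/\alpha_0)^{3rw^2}\leq1/k$. Applied to complete bipartite graphs, \eqref{E:graph} proves \eqref{E:hyp} for every $\phi$ with $0\leq\phi\leq U^r$ and mean at most $2$.

\smallskip
\emph{Step 2: bounded weights.} Write $f_\pm=\mu_\pm+g_\pm$, where $\mu_\pm=\E_hf_\pm(a,h)$, and put $Y_\pm(a,a')=\E_h\,g_\pm(a,h)g_\pm(a',h)$. For every $j$,
$$
\E\,Y_\pm^j=\E_{\bh\in H^j}\Bigl(\E_a\prod_{i=1}^jg_\pm(a,h_i)\Bigr)^2\geq0 .
$$
Since $\E_hf_\pm(a,h)f_\pm(a',h)=\mu_\pm^2+Y_\pm$, the bound \eqref{E:graph} gives $\E(\mu_\pm^2+Y_\pm)^{r/\eps}\leq C^r$. Keeping only the term of order $r$ in the binomial expansion, we get $\E\,Y_\pm^r\leq(C\eps)^r$.

Let $\phi\colon H\to[-1,1]$. Expanding $r$-th powers and applying the Cauchy--Schwarz inequality in $\bh$, we see that $\E_h\phi(h)g_\pm(a,h)$ and $\E_h\phi(h)g_+(a,h)g_-(b,h)$ have $L^r$ norm $O(\sqrt\eps)$. Therefore
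\begin{equation}\label{E:flat}
\bigl\|\E_h\,\phi(h)f_+(a,h)f_-(b,h)-\E\phi\bigr\|_r\ll1/w .
\end{equation}

\emph{Step 3: a single denominator.} We claim that
\begin{equation}\label{E:single}
\|F_1-1\|_r\ll1/w,\qquad\|F_u\|_r\ll1/w\quad(1<u\leq U).
\end{equation}
The first bound is \eqref{E:flat}. For the second, we can replace $a-b$ in the argument of $\nu_u$ in \eqref{E:Fu} by a fixed residue $t$, at the cost of a factor $u^{1/r}\leq2$. If $u$ is squarefree, then $|\nu_u|\leq1$ and $|\E_h\nu_u(h+t)|\leq1/w$, so \eqref{E:flat} applies. Otherwise $\|\nu_u\|_1\leq2/w$ by \eqref{E:local}, and we use the second bound in \eqref{E:hyp} with $\phi=(w/2)|\nu_u(\cdot+t)|$.

\smallskip
\emph{Step 4: all denominators.} Expand $\E(\sum_{1<\sz u\leq U}F_u)^r$ as a sum over tuples $\bu$. By \eqref{E:count}, at most $m^{Cdr}w^{r/2}$ tuples have $\sz{\lcm\bu}\leq w^{r/2}$. By \eqref{E:single} and H\"older's inequality, each contributes at most $(C/w)^r$. By Proposition~\ref{P:moment}, summed over the powers of two $V>w^{r/2}$, the other tuples contribute at most $m^{Cdr}w^{-r/200}$. Since $d\log m\ll c_0\log w$, we can choose $c_0$ so that
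$$
\Bigl\|\sum_{\sz u\leq U}F_u-1\Bigr\|_r\leq m^{Cd}w^{-1/200}\leq1/8 .
$$
So this sum is at least $3/4$ outside a set of measure $2^{-r}\leq\alpha_0/8$. Finally, Corollary~\ref{C:tail}, applied to $\alpha_0f_\pm$ with exponent $2$, gives
$$
\Bigl\|\sum_{U<\sz u\leq R}F_u\Bigr\|_2\ll\alpha_0^{-2}U^{-1/400}=\alpha_0^2 .
$$
So this sum has modulus at most $1/4$ outside a set of measure $\alpha_0/8$.
\end{proof}

\subsection{Bohr sets}
Fix $N$. For a finite set $\Theta\subset\R$, a \emph{modulus} $q\leq N$ and a \emph{radius} $\rho>0$, let
$$
\Bohr(\Theta,q,\rho)=\{n\in q\Z\colon|n|\leq\rho N,\ \|\theta n\|_{\R/\Z}\leq\rho\text{ for all }\theta\in\Theta\}.
$$
Its \emph{rank} is $D=|\Theta|+1$. By the pigeonhole principle, it has at least $(\rho/2)^DN/q$ elements when $\rho\leq1$, and doubling the radius multiplies its size by at most $4^D$. It is \emph{regular} if, for $|\eta|\leq c/D$, multiplying the radius by $1+\eta$ multiplies the size by $1+O(D|\eta|)$. The doubling bound implies that every interval $[\rho/2,\rho]$ contains a regular radius (see \cite[Section 4.4]{TV}).

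The next lemma is analogous to the passage to a highly divisible progression in~\cite{FK}. The quantity $\varphi(q)$ in its proof is the energy of a projection on the $q$-periodic functions.

\begin{lemma}\label{L:divisible}
Let $|\Theta|<D$, $\rho\leq1$ and $Y\geq2$. Let $q$ be a square with $q^*:=qY^{CD\log(8/\rho)}\leq N$. Then there is a square $q'\leq q^*$, divisible by $q$, such that $\Bohr(\Theta,q',\rho)/q'$ meets every residue class to every modulus $n\leq Y$.
\end{lemma}

\begin{proof}
Let $S=\Bohr(\Theta,1,\rho/4)$ and
$$
\varphi(q)=q\,\PP_{s,s'\in S}(q\mid s-s')=\sum_{j\bmod q}|\E_{s\in S}\,e(js/q)|^2 .
$$
Then $1\leq\varphi(q)\leq\varphi(qn)$, and $\varphi(q)\leq3N/|S|\leq3(8/\rho)^D$ for $q\leq N$. Replace $q$ by $qn^2$ as long as some $n\leq Y$ satisfies $\varphi(qn^2)>\frac32\varphi(q)$. This stops after $O(D\log(8/\rho))$ steps, at a square $q'$ with $\varphi(q'n)\leq\frac32\varphi(q')$ for all $n\leq Y$.

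By the Cauchy--Schwarz inequality, no class of $s-s'$ modulo $q'n$ is more likely than $0$. So each class has probability at most $\frac3{2n}\PP(q'\mid s-s')$. Hence $((S-S)\cap q'\Z)/q'$ meets at least $2n/3$ classes modulo $n$, and its difference set meets all of them.
\end{proof}

Put $\kappa=w^{-3}$, $k=w^7$ and $\lambda=e^{-w}$. From now on, Bohr sets have radius at most $1$ and rank $D\leq e^{\sqrt w}$, so that $D\lambda$ is negligible in comparison with $\kappa\alpha_0$. A \emph{narrow copy} of a Bohr set of radius $\rho$ is a regular Bohr set with the same $\Theta$ and $q$, and with radius in $[\lambda\rho/2,\lambda\rho]$. A \emph{descendant} of $T$ is a regular Bohr set contained in $T$, with the same modulus, whose rank is larger by at most $w^{O(1)}$ and whose radius is smaller by a factor of at most $\exp(w^{O(1)})$.

We use the following almost periodicity theorem.

\begin{theorem}[{Schoen and Sisask \cite[Theorem 5.4]{SS}}]\label{T:SS}
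Let $T$ be a Bohr set of modulus $q$, and let $A_1,A_2,S$ be nonempty subsets of $q\Z\cap[-2N,2N]$. Suppose that $|A_2+T|\leq e^n|A_2|$ and $|S|\leq e^n|A_1|$, where $1\leq n\leq w^{O(1)}$. Then $T$ has a descendant $T'$ such that for all $s\in T'$,
$$
\bigl|\PP_{A_1\times A_2}(a_1-a_2+s\in S)-\PP_{A_1\times A_2}(a_1-a_2\in S)\bigr|\leq\kappa .
$$
\end{theorem}

The result in~\cite{SS} is stated for regular Bohr sets in a finite group, with $|A_1|\leq|S|$. The rank grows by $(n/\kappa)^{O(1)}$ and the radius shrinks by a factor $e^{O(n)}(Dn/\kappa)^{O(1)}$. To obtain the form above, divide by $q$ and work modulo a prime $N'\in[50N/q,100N/q]$. Round the numbers $q\theta$ to multiples of $1/N'$ and add the frequency $1/N'$. The cyclic Bohr set with these frequencies and any radius at most $\rho/100$ lies in $T/q$. No sum wraps around, and $S/q$ can be enlarged, if necessary, by irrelevant points of $[10N/q,20N/q]$.

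The next two lemmas are forms of arguments of Kelley and Meka~\cite{KM}; see~\cite{BS2,FHHK} for versions with Bohr sets. For a finite set $E$, write
$$
\|E\|_T=\bigl(\E_{t,t'\in T}\,|E\cap(E+t-t')|^k\bigr)^{1/k}.
$$

\begin{lemma}\label{L:sift}
Let $T$ be a regular Bohr set. Suppose that $|E-T|\leq e^{4\ell}|E|$ and $\tau:=\|E\|_T/|E|\geq e^{-4\ell}$. Then $E$ has density at least $(1-4\kappa)\tau$ on a translate of a descendant of $T$.
\end{lemma}

\begin{proof}
Let $S=\{s\colon|E\cap(E+s)|\geq(1-\kappa)\tau|E|\}$ and $\beta=e^{-4k\ell}$. For $\bh\in(E-T)^k$, let $T_\bh=\{t\in T\colon t+h_i\in E\text{ for all }i\}$. A pair $(t,t')$ lies in $T_\bh^2$ for exactly $|E\cap(E+t-t')|^k$ values of $\bh$. Thus
$$
\sum_\bh|T_\bh|^2=|T|^2(\tau|E|)^k .
$$
Pairs with $t-t'\notin S$ account for a proportion at most $(1-\kappa)^k\leq\kappa/2$ of this sum. The $\bh$ with $|T_\bh|<\beta|T|/2$ account for at most a quarter. So some $A_1=T_\bh$ satisfies $|A_1|\geq\beta|T|/2$ and $\PP_{A_1\times A_1}(t-t'\notin S)\leq\kappa$.

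Let $T_1$ be a narrow copy of $T$, and $T_2$ a narrow copy of $T_1$. The uniform measure on $A_1$ is a convex combination of the uniform measures on the sets $A_1\cap(x+T_1)$, with weights proportional to their sizes. Since $|T+T_1|\leq2|T|$, the sets of size less than $\beta|T_1|/16$ have total weight at most $1/4$. So one of the other sets, call it $A_2$, satisfies $\PP_{A_1\times A_2}(t-t'\notin S)\leq2\kappa$.

We have $|A_2+T_2|\leq2|T_1|$ and $|A_1-A_2|\leq2|T|$. Apply Theorem~\ref{T:SS} to $T_2$ and $S\cap(A_1-A_2)$. For all $s$ in a descendant $T'$, we get $\PP(t-t'+s\in S)\geq1-3\kappa$. Hence for some $t,t'$,
$$
\E_{s\in T'}|E\cap(E+t-t'+s)|\geq(1-4\kappa)\tau|E| ,
$$
and the result follows by averaging over the points of $E$.
\end{proof}

\begin{lemma}\label{L:rect}
Let $T$ be a Bohr set and let $|A_i+T|\leq e^{2\ell}|A_i|$ for $i=1,2$. Suppose that $\PP_{A_1\times A_2}(a_1+a_2\in E)\geq\tau\geq\alpha_0$. Then $E$ has density at least $(1-O(\kappa))\tau$ on a translate of a descendant of $T$.
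\end{lemma}

\begin{proof}
The set $A_1'$ of those $a_1$ with $\PP_{a_2}(a_1+a_2\in E)\geq(1-\kappa)\tau$ has at least $\kappa\tau|A_1|$ elements. So there are a descendant $T_1$ of $T$ and a set $P=A_1'\cap(x+T_1)$ with $\beta:=|P|/|T_1|\geq e^{-3\ell}$. Let $T_2$ be a narrow copy of $T_1$. If $\|P\|_{T_2}>(1+6\kappa)\beta|P|$, then Lemma~\ref{L:sift} lets us change $T_1$ and $x$ so as to multiply $\beta$ by at least $1+\kappa$. This can happen only $O(\ell/\kappa)$ times. So we can assume that
\begin{equation}\label{E:P}
\|P\|_{T_2}\leq(1+6\kappa)|P|^2/|T_1| .
\end{equation}

The set $A_2'$ of those $a_2$ with $|E\cap(P+a_2)|\geq(1-2\kappa)\tau|P|$ has at least $\kappa\tau|A_2|$ elements. As $T_2-T_2\subset T$, there is $x'$ with $\PP_{t,t'\in T_2}(x'+t-t'\in A_2')\geq e^{-3\ell}$. Let $E'=(E-x')\cap(P+T_2-T_2)$. Then
$$
(1-3\kappa)\tau|P|\leq\bigl(\E_{t,t'\in T_2}|(E'+t')\cap(P+t)|^k\bigr)^{1/k}\leq\|E'\|_{T_2}^{1/2}\,\|P\|_{T_2}^{1/2}.
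$$
The second inequality follows by expanding the $k$-th power and applying the Cauchy--Schwarz inequality. By \eqref{E:P},
$$
|E'|\geq\|E'\|_{T_2}\geq(1-O(\kappa))\tau^2|T_1| .
$$
If $|E'|\geq\tau|T_1|$, then by regularity $E$ has density at least $(1-\kappa)\tau$ on $x+x'+T_1$. Otherwise $\|E'\|_{T_2}/|E'|\geq(1-O(\kappa))\tau$. Since $|E'-T_2|\leq2|T_1|$, Lemma~\ref{L:sift} applies to $E'$ and completes the proof.
\end{proof}

\subsection{Multiple recurrence}
We now locate the piece of $A$ on which we count. It is important that the density of $B$ and $H$ below does not depend on $Z$.

\begin{proposition}\label{P:piece}
There is an absolute constant $C_1\geq1$ with the following property. Let $Z\geq e^w$ and $\log N\geq(\log Z)^{C_1}$, and let $A\subset[1,N]$ satisfy $|A|\geq3\alpha_0N$. Then there exist integers $x$, $q_0\geq1$ and $X\geq\sqrt N$, a number $\alpha\in[\alpha_0,1]$, and sets $B,H,A_0\subset\Z$ and $A_\pm\subset\pm[1,X]$, such that:
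\begin{enumerate}
\item[(i)] $B$ and $H$ are $Z$-equidistributed and have at least $\exp(-w^{C_1})X$ elements;
\item[(ii)] $x+4Wq_0^2z\in A$ for $z\in A_0$, and $x+q_0^2(4Wz\pm1)\in A$ for $z\in A_\pm$;
\item[(iii)] $\PP_{a,b\in B}(a+b\in A_0)\geq\alpha_0/2$;
\item[(iv)] $A_+-2a\subset H$ for all $a\in B$, and $f_\pm(a,h)=\alpha^{-1}\one_{A_\pm}(2a\pm h)$ are spread on $B\times H$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use a density increment argument. At each stage, $A$ has density at least $\alpha$ on a translate of a regular set $B^*=\Bohr(\Theta,q,\rho)$, where $Wq$ is a square. By averaging, we can start with $\alpha=\alpha_0$, $\Theta=\emptyset$, $q=W$ and $\rho\geq1/2$.

Apply Lemma~\ref{L:divisible} to the square $Wq$, with $Y=4WZ$ and radius $\rho_*=\lambda^3\rho/Y$. Let $q'=q_0^2$ be the resulting square and put $q''=4Wq'$. Let $H'$ be a narrow copy of $\Bohr(\Theta,q'',\rho)$, of radius $\rho_1$, and let $B'$ be a narrow copy of $H'$, of radius $\rho_2$.

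The set $\Bohr(\Theta,q'',\rho_*)/q''$ meets every class to every modulus up to $Z$. So if $1<\den\xi\leq Z$, it contains some $t$ with $|1-e(\xi t)|\geq1$. By regularity, translation by $t$ changes the uniform measures on $B'/q''$ and $H'/q''$ by at most $1/Z$ in $\ell^1$. Hence both sets are $Z$-equidistributed.

There is also $t_0\in\Bohr(\Theta,q',\rho_*)$ with $t_0\equiv q'\pmod{q''}$. Note that $4Wt_0$ is a nonzero element of $H'$. Write $\max H'=q''M$, and define $d_0$ and $n_0$ by
$$
d_0=t_0+4q''M=q'(4Wn_0+1).
$$
Then $3M\leq n_0\leq5M$ and $d_0\in\Bohr(\Theta,q,5\lambda\rho)$. By the regularity of $B^*$, each of the three quantities
$$
\E_{h\in H'}\one_A(x+d_0+h),\qquad\E_{h\in H'}\one_A(x-d_0+h),\qquad\E_{a,b\in B'}\one_A(x+a+b)
$$
has mean at least $(1-\eps)\alpha$ as $x$ ranges over our translate of $B^*$. If $A$ has density at least $(1+\eps)\alpha$ on a translate of $H'$ or $B'$, we pass to the next stage. Otherwise there is $x$ for which all three quantities lie in $[(1-5\eps)\alpha,(1+\eps)\alpha]$. Put
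$$
S_\pm=(A-x\mp d_0)\cap\Bohr(\Theta,q'',\rho_1-2\rho_2).
$$
For $a\in B'$ we have $S_\pm-2a\subset H'=-H'$. So the functions $\alpha^{-1}\one_{S_\pm}(2a\pm h)$ on $B'\times H'$ have mean in $h$ equal to $|S_\pm|/(\alpha|H'|)$, which is within $6\eps$ of $1$.

Suppose that one of them violates \eqref{E:spread}. By bilinearity it does so for the indicators of sets $B''\subset B'$ and $H''\subset H'$. These have relative density at least $\alpha_0e^{-\ell}$, and
$$
\PP_{B''\times H''}(2a\pm h\in S_\pm)\geq(1+2\eps)\alpha .
$$
Let $T=\Bohr(\frac12\Theta\cup\{1/(2q'')\},q'',\lambda\rho_2)$. Every element of $T$ is twice an element of $\Bohr(\Theta,q'',\lambda\rho_2)$. So Lemma~\ref{L:rect} applies to the sets $\{2a\colon a\in B''\}$ and $\pm H''$. It shows that $A$ has density at least $(1+\eps)\alpha$ on a translate of a descendant of $T$, and again we pass to the next stage. In all cases the new modulus is $q''$, and $Wq''$ is a square.

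There are at most $w^3$ stages. So all ranks are at most $w^{O(1)}$ and the radii $\rho,\rho_1,\rho_2$ are at least $\exp(-w^{O(1)})$, independently of $Z$. All moduli are at most $\exp((\log Z)^{O(1)})$. For large $C_1$ this is less than $N^{1/3}$, which also justifies the uses of Lemma~\ref{L:divisible}. At the last stage both functions are spread. The required properties then hold with $X=\lfloor N/q''\rfloor$ and
$$
B=B'/q'',\quad H=n_0+H'/q'',\quad A_0=\{z\colon x+q''z\in A\},\quad A_\pm=\pm n_0+S_\pm/q''.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Put $\delta=\exp(-4w^{C_1})$. Choose an absolute constant $C_2\geq1$ such that $R=\exp(w^{C_2})$ is admissible in Theorem~\ref{T:char}, and let $Z=R^w$. Given a large $N$, take $w=\lfloor(\log N)^{c_1}\rfloor$, with $c_1>0$ so small that $\log N\geq(\log Z)^{C_1}$ and $\sqrt N\geq R^{3w}$. If $c$ is small enough, the set $A$ in the statement satisfies $|A|\geq3\alpha_0N$. Apply Proposition~\ref{P:piece}, and let $F=\sum_{\sz u\leq R}F_u$. By (iii) and Proposition~\ref{P:count},
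\begin{equation}\label{E:lower}
\E_{a,b\in B}\,\one_{A_0}(a+b)\,F(a,b)^2\geq\alpha_0/16 .
\end{equation}

Let $D$ and $D_R$ be the functions in the proof of Theorem~\ref{T:char}. By (iv) and the substitution $n=h+a-b$,
$$
F(a,b)=\frac{X}{\alpha^2|H|}\,D_R(a+b).
$$
If $D$ vanished on $A_0$, then by Theorem~\ref{T:char} and (i) the left side of \eqref{E:lower} would be at most
$$
\frac{X^2}{\alpha^4|H|^2|B|}\sum_z|D(z)-D_R(z)|^2\leq\alpha_0^{-4}\exp(-w^{C_1})<\alpha_0/16 .
$$
Hence there are $z\in A_0$ and $n,y\in\N$ with $z\pm n\in A_\pm$ and $4Wn+1=y^2$. Put $x'=x+4Wq_0^2z$. By (ii), the three integers
$$
x'-(q_0y)^2,\qquad x',\qquad x'+(q_0y)^2
$$
belong to $A$, and this completes the proof.
\end{proof}

\end{document}
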